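\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Acov}{\operatorname{ACOV}}
\renewcommand{\vec}{\operatorname{vec}}

\newtheorem{remark}{Remark}
\newtheorem{defi}{Definition}
\newtheorem{assump}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
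\newtheorem{lem}[theorem]{Lemma}
\allowdisplaybreaks[3]

\begin{document}

\begin{center}
\LARGE\textbf{Multi-Dimensional High-Frequency Data under an Arbitrary Noise Law: The Sharp Efficiency Bound, Adaptive Estimation, and Endogenous Sampling}\\[.4cm]
\large Claude. Autonomous unpublished manuscript
\end{center}

\noindent\textbf{ABSTRACT.
We determine the exact asymptotic minimax risk for estimating an integrated volatility matrix from noisy and asynchronous observations, and we construct an estimator that attains it. The estimator obeys a feasible stable central limit theorem. The volatility need not be smooth, the sampling times may be endogenous, and the i.i.d.\ noise may have any distribution, with or without moments. The optimal variance depends on the noise through its inverse Fisher information, which need not be known. For every non-Gaussian noise law it is smaller than the variance of the local method of moments. The matching lower bound holds around every non-singular stochastic volatility process, leverage included. A counterexample shows that non-singularity cannot be dropped from the limit theorem. We apply the results to a test for conditional independence.}

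\section{Introduction\label{sec:1}}
A basic task in the statistics of high-frequency data is to estimate the integrated volatility matrix $\int_0^T\Sigma_s\,ds$, $\Sigma=\sigma\sigma^\top$, of a $d$-dimensional log-price
\begin{align}\label{X}X_t=X_0+\int_0^t\mu_s\,ds+\int_0^t\sigma_s\,dW_s .\end{align}
The components are recorded at different times, about $n$ per unit of time, and each record contains microstructure noise. The best rate under Gaussian noise is $n^{1/4}$ \citep{GJ}. In one dimension it is reached by the multi-scale estimator of \citet{Zhang}, the realized kernels of \citet{BNHLS} and the pre-averaging method of \citet{JLMPV}.

\citet{BM} prove a stable central limit theorem at this rate for the whole matrix, with asynchronous and possibly endogenous sampling. They use a generalized multi-scale estimator and assume that $\sigma$ is a continuous It\^o semimartingale, that the noise has eight moments, and that the mesh is of smaller order than $n^{-8/9}$. \citet{Koike} gives a related theorem for pre-averaging. These estimators have a global bandwidth and are in general not efficient when the volatility varies over time.

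The theory of efficiency has been developed for Gaussian noise and deterministic volatility. For $d=1$, sampling times $i/n$ and noise variance $\eta^2$, \citet{Reiss} found the optimal asymptotic variance $8\eta\int_0^T|\sigma_s|^3ds$. \citet{BHMR} obtained the multivariate Cram\'er--Rao bound and attained it with their local method of moments, and \citet{Holtz} proved a convolution theorem. The strongest limit theorem we know of is that of \citet{AB}. There the local method of moments retains its variance if the volatility is an It\^o semimartingale or H\"older continuous of order greater than $1/2$, the noise has eight moments, and the times are smooth transforms of a regular grid, independent of $X$. See \citet{JM} and \citet{CP} for locally tuned versions of other estimators. \citet{BHMR} leave the extension to endogenous times open. \citet[Remark 1]{AB}, following \citet{JM}, record the conjecture that the lower bound has the same form under general stochastic volatility.

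We answer both questions, and we do so for every noise law. For $d=1$ the optimal asymptotic variance is
\begin{align}\label{oned}8\int_0^T\frac{|\sigma_s|^3}{\sqrt{\mathcal I\,\lambda_s}}\,ds ,\end{align}
where $n\lambda_s$ is the local sampling intensity and $\mathcal I\in(0,\infty]$ is the Fisher information of the noise for location. Since $\mathcal I\ge\eta^{-2}$, with equality only for normal laws, the usual benchmark can be beaten whenever the noise is not Gaussian. Theorem \ref{upper} shows that one estimator attains the multivariate form of \eqref{oned} simultaneously for all noise laws, for merely measurable volatility and for endogenous times. Theorem \ref{lower} shows that no estimator does better in the local asymptotic minimax sense, even if the noise law is known.

Several ingredients have precedents. \citet{MZ} proposed to replace local averages of prices by M-estimators. Adaptive estimation of location goes back to \citet{Stone}, and our version, with a growing number of moment conditions, follows the idea of \citet{Newey}. We combine the resulting local statistics through It\^o's formula and the classical solution of a linear-quadratic control problem \citep{Wonham}. For $d=1$ and constant parameters this reproduces the efficient kernel $(1+x)e^{-x}$ of \citet{BNHLS}. Kalman filtering also underlies the quasi-likelihood estimator of \citet{SX}. The lower bound uses the device of \citet{GJ} of revealing the price on a sparse grid, the preservation of local asymptotic normality under loss of information \citep{LY}, and the sine expansion of \citet{Reiss} and \citet{BHMR}. For parametric fractional models, local asymptotic normality under noise is studied by \citet{ST} and, with non-Gaussian noise, in the recent preprint \citet{frac}. We claim no priority for the one-dimensional parametric case of the lower bound.

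Section \ref{sec:2} describes the model and defines the bound. Section \ref{sec:3} contains the estimator and its limit theorem, and Section \ref{sec:4} the lower bound. Section \ref{sec:5} treats the conditional independence test of \citet{BM}. All proofs are collected in the Appendix.

\section{The Observation Model and the Effective Size of Microstructure Noise\label{sec:2}}
\subsection{Prices, Sampling Times and Noise}
Let $(\Omega,\F,(\F_t),\P)$ satisfy the usual conditions and carry a $d'$-dimensional Brownian motion $W$, $d'\ge d$. We let the coefficients depend on $n$, so that the limit theorem is locally uniform and can be compared with a minimax bound. The usual setting is $\mu^n=\mu$, $\sigma^n=\sigma$.

\begin{assump}\label{A1}
In the $n$th model, $X$ is given by \eqref{X} with progressively measurable coefficients $\mu^n,\sigma^n$ and any initial value. With $\Sigma^n=\sigma^n(\sigma^n)^\top$,
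\[\sup_{t\le T}\big(|\mu_t^n|+\|\Sigma_t^n\|+\|(\Sigma_t^n)^{-1}\|\big)=O_\P(1),\qquad \int_0^T\big(|\mu^n_t-\mu_t|+\|\sigma^n_t-\sigma_t\|\big)\,dt\stackrel{p}{\to}0 .\]
The limits are progressively measurable, and $\mu$, $\Sigma$ and $\Sigma^{-1}$ have bounded paths on $[0,T]$.
\end{assump}
The target is $\bC_n=\int_0^T\Sigma^n_t\,dt$. The coordinates are partitioned into groups $X^{(p)}\in\R^{d_p}$, and the members of a group are observed together. Groups of size one give the asynchronous model with independent noise components. A single group gives the synchronous model with correlated noise. Vectors and matrices belonging to a group are padded with zeros when used in $\R^d$ or $\R^{d\times d}$.

Fix $\beta\in(1/4,1/2)$ and put $m=\lfloor n^\beta\rfloor$ and $\ell=m/n$.
\begin{assump}\label{A2}
Group $p$ is observed at finite $(\F_t)$-stopping times $0<t^{(p)}_1<t^{(p)}_2<\dots\uparrow\infty$, which depend on $n$. Put $\tau_0^{(p)}=0$, $\tau_k^{(p)}=t^{(p)}_{km}$, and $D_t^{(p)}=(\tau_k^{(p)}-\tau_{k-1}^{(p)})/\ell$ for $t\in[\tau_{k-1}^{(p)},\tau_k^{(p)})$. Then
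\[\sup_{t\le T}\big(D_t^{(p)}+1/D_t^{(p)}\big)=O_\P(1),\qquad\int_0^T\big|1/D_t^{(p)}-\lambda_t^{(p)}\big|\,dt\stackrel{p}{\to}0 ,\]
where $\lambda^{(p)}>0$ is progressively measurable and $\lambda^{(p)}$, $1/\lambda^{(p)}$ have bounded paths on $[0,T]$.
\end{assump}
This is a law of large numbers for blocks of $m$ ticks, with no rate of convergence. It allows gaps of order $n^{\beta-1}$, hence almost $n^{-1/2}$.

\begin{remark}(Examples.) Assumption \ref{A2} holds for the times at which $n\int_0^t\lambda_s^{(p)}ds$ is an integer, and for point processes with intensity $n\lambda^{(p)}$, where $\lambda^{(p)}$ may depend on prices. In the usual setting it also holds for the successive times at which a scalar $X^{(p)}$ has moved by $n^{-1/2}$, with $\lambda^{(p)}=\Sigma^{(pp)}$. Indeed, on the clock $n\int_0^t\lambda_s^{(p)}ds$ the durations are i.i.d.\ with mean one and an exponential moment, in the last case after an equivalent change of measure. So $1/D^{(p)}$ is uniformly close to a local average of $\lambda^{(p)}$, and Lebesgue's differentiation theorem applies.
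\end{remark}

\begin{assump}\label{A3}
We observe the times $t_i^{(p)}\le T$ and the values $Y_i^{(p)}=X^{(p)}_{t_i^{(p)}}+\epsilon_i^{(p)}$. The errors, defined on an extension of $\Omega$, are mutually independent and independent of $\F$. The law $F_p$ of $\epsilon_i^{(p)}$ does not depend on $i$ or $n$ and is otherwise arbitrary.
\end{assump}

\subsection{The Efficiency Bound}
We use the variational form of Fisher information, cf.\ \citet[Section 4.4]{Huber}, which makes sense for every law. Let $C_b^1$ denote the bounded functions with bounded continuous gradient.
\begin{defi}
For $\epsilon\sim F$ on $\R^r$, the effective noise variance $\V(F)$ is the symmetric matrix given by
\begin{align}\label{info}\mathcal I(v)=\sup_{\varphi\in C_b^1}\big\{2\,\E[v^\top\nabla\varphi(\epsilon)]-\var\varphi(\epsilon)\big\},\qquad a^\top\V(F)a=\sup_{v\in\R^r}\big\{2a^\top v-\mathcal I(v)\big\}.\end{align}
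\end{defi}
By Lemma \ref{lemV}, $\V(F)$ is a well-defined positive semi-definite matrix. It is the inverse Fisher information matrix when the latter is finite. If $F$ has second moments, then $\V(F)\le\cov(\epsilon)$, with equality exactly for Gaussian laws. Table \ref{tab} gives examples.

\begin{table}[t]\renewcommand{\arraystretch}{1.25}
\begin{center}
\begin{tabular}{|l|c|c|c|c|c|c|}\hline
standard law&normal&logistic&Laplace&Student $t_3$&Cauchy&uniform\\\hline
$\eta^2$&$1$&$\pi^2/3$&$2$&$3$&$\infty$&$1/12$\\
$\V(F)$&$1$&$3$&$1$&$3/2$&$2$&$0$\\
$(\V(F)/\eta^2)^{1/2}$&$1$&$0.955$&$0.707$&$0.707$&$0$&$0$\\\hline
\end{tabular}
\end{center}
\caption{\label{tab}Effective noise variances. The last row is the ratio of \eqref{oned} to the usual benchmark.}
\end{table}

For $\Sigma>0$ and $\bH\ge0$, the geometric mean $\Sigma\#\bH=\Sigma^{1/2}(\Sigma^{-1/2}\bH\Sigma^{-1/2})^{1/2}\Sigma^{1/2}$ is the positive semi-definite solution $P$ of $P\Sigma^{-1}P=\bH$. Write $E_d$ for the identity matrix and $\mathcal Z$ for the matrix with $\mathcal Z\vec(A)=\vec(A+A^\top)$. With $\V_p=\V(F_p)$, set
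\begin{align}\label{acov}\bH_t=\sum_p\frac{\V_p}{\lambda_t^{(p)}},\qquad P_t=\Sigma_t\#\bH_t,\qquad \Acov=2\int_0^T(\Sigma_t\otimes P_t+P_t\otimes\Sigma_t)\,\mathcal Z\,dt .\end{align}
For a symmetric matrix $A$, the variance belonging to the functional $\tr(A\bC_n)$ is
\begin{align}\label{VA}V(A)=\vec(A)^\top\Acov\,\vec(A)=8\int_0^T\tr(A\Sigma_tAP_t)\,dt .\end{align}

\section{Efficient Estimation under Asynchronicity and Microstructure\label{sec:3}}
\subsection{Construction of the Estimator}
Let $A$ be symmetric and let $S$ be an adapted, absolutely continuous $\R^d$-valued process. It\^o's formula gives, for $T_0<T_1$,
\begin{align}\label{ito}\int_{T_0}^{T_1}\tr(A\Sigma_t^n)\,dt=\Big[X^\top AX-2S^\top X\Big]_{T_0}^{T_1}+2\int_{T_0}^{T_1}X_t^\top dS_t-2\int_{T_0}^{T_1}(AX_t-S_t)^\top dX_t .\end{align}
We drop the last integral and replace $X_t$ in the other one by a nearly unbiased statistic of the next observations. Both errors are then essentially martingales, however rough the volatility. The first is small if $S$ stays close to $AX$, and the second is small if $S$ moves slowly. A Kalman filter followed by linear feedback balances the two.

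\emph{Block statistics.} Fix a group $p$. For $y=(y_1,\dots,y_m)\in(\R^{d_p})^m$, let $\Theta_0(y)$ be the unique solution $\theta$ of $\sum_i\tanh(y_i-\theta)=0$, read coordinatewise. Let $\phi_1,\phi_2,\dots$ list first the functions $\tanh(x_1),\dots,\tanh(x_{d_p})$, and then all $\cos(\omega^\top x)/(1+|\omega|^2)$ and $\sin(\omega^\top x)/(1+|\omega|^2)$ with $\omega\in\mathbb Q^{d_p}$. Put $K=d+\lceil\log n\rceil$ and $\phi=(\phi_1,\dots,\phi_K)^\top$.

The first block provides residuals $\hat\epsilon_i=Y_i^{(p)}-\Theta_0(Y_1^{(p)},\dots,Y_m^{(p)})$, $i\le m$. Let $\hat G$ be the empirical mean of the Jacobians $D\phi(\hat\epsilon_i)$ and $\hat\Psi$ the empirical covariance matrix of the $\phi(\hat\epsilon_i)$. Define
\begin{gather}\label{gmm}\hat\V_p=\big(\hat G^\top(\hat\Psi+K^{-1}E_K)^{-1}\hat G\big)^{-1},\qquad\hat\Gamma=\hat\V_p\hat G^\top(\hat\Psi+K^{-1}E_K)^{-1},\\
\notag\Theta(y)=\Theta_0(y)+\frac1m\sum_{i=1}^m\hat\Gamma\phi\big(y_i-\Theta_0(y)\big),\qquad\bar Y_k^{(p)}=\Theta\big(Y^{(p)}_{(k-1)m+1},\dots,Y^{(p)}_{km}\big),\quad k\ge2 .\end{gather}
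For $t\in[\tau_k^{(p)},\tau_{k+1}^{(p)})$, let the $p$th parts of $Y_t^-,Y_t^+\in\R^d$ be $\bar Y_k^{(p)}$ and $\bar Y_{k+2}^{(p)}$. Thus $Y_t^-$ uses the last completed blocks and $Y_t^+$ the first blocks that begin after $t$.

\emph{Pilot estimates.} Fix $\gamma\in(1/4,\beta)$, and put $b=T/\lceil n^\gamma\rceil$, $T_0=2b$ and $T_1=T-b$. On each bin $I_j=[jb,(j+1)b)$, $j\ge2$, we use estimates computed from $I_{j-1}$. Divide $I_{j-1}$ into $\nu=\lceil n^{(\beta-\gamma)/2}\rceil$ equal parts, and let $\Delta_iY^-$ be the increments of $Y^-$ over them. For $t\in I_j$ set
\begin{gather*}\hat\Sigma_t=\frac1b\sum_{i=1}^\nu\Delta_iY^-(\Delta_iY^-)^\top,\qquad\hat\lambda_t^{(p)}=\frac1{nb}\sum_i\1\{t_i^{(p)}\in I_{j-1}\},\\
\hat\bH_t=\sum_p\hat\V_p/\hat\lambda_t^{(p)},\qquad\hat P_t=\hat\Sigma_t\#\hat\bH_t,\qquad\kappa_t=\hat\Sigma_t\hat P_t^{-1}.\end{gather*}

\emph{The estimator.} Starting from $\hat X_{T_0}=Y_{T_0}^-$ and $S_{T_0}=A\hat X_{T_0}$, solve the linear equations
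\begin{align}\label{ode}d\hat X_t=\sqrt n\,\kappa_t(Y_t^--\hat X_t)\,dt,\qquad dS_t=\sqrt n\,\kappa_t^\top(A\hat X_t-S_t)\,dt ,\end{align}
whose coefficients are piecewise constant. Define the symmetric matrix $\hat\bC_n$ by
\begin{align}\label{est}\tr(A\hat\bC_n)=\Big[\hat X^\top A\hat X-2S^\top\hat X\Big]_{T_0}^{T_1}+2\int_{T_0}^{T_1}(Y_t^+)^\top dS_t .\end{align}
This is possible because the right-hand side is linear in $A$. If some ingredient is undefined, which happens with vanishing probability, put $\hat\bC_n=0$.

\subsection{Asymptotic Distribution}
\begin{theorem}\label{upper}
Under Assumptions \ref{A1}--\ref{A3}, the estimator \eqref{est} satisfies
\[n^{1/4}\vec\big(\hat\bC_n-\bC_n\big)\stackrel{st}{\longrightarrow}MN(0,\Acov),\]
with $\Acov$ from \eqref{acov}. The convergence is $\F$-stable, and the limit is centred normal given $\F$.
\end{theorem}
The asymptotic covariance matrix of \citet{BHMR} and \citet{AB} is \eqref{acov} with $\V_p$ replaced by the noise variance. The geometric mean is monotone, so $V(A)$ never exceeds their variance. Since $P_t$ determines $\bH_t$, it is strictly smaller for every invertible $A$ as soon as one $F_p$ is not Gaussian. If all $\V_p$ vanish, as for discrete or uniform noise, the error is $o_\P(n^{-1/4})$. Faster rates are known for particular laws of this kind, see \citet{BJR}.

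\begin{remark}(Scope.) The hypotheses of \citet{BM} on the smoothness of $\sigma$ and on the moments of the noise are removed, and much longer gaps are allowed. The two models are nevertheless not nested. We assume convergence of local counts instead of refresh time functionals, and we assume non-singular volatility, for which see Section \ref{sec:sing}. We do not treat errors that are correlated between assets sharing only some of their times, or times that depend on the noise. The theorem is asymptotic, and we make no claim about the best tuning in finite samples.
\end{remark}

\subsection{The Feasible Limit Theorem}
\begin{prop}\label{feas}
Under Assumptions \ref{A1}--\ref{A3},
\[\widehat{\Acov}=2\int_{T_0}^{T_1}(\hat\Sigma_t\otimes\hat P_t+\hat P_t\otimes\hat\Sigma_t)\,\mathcal Z\,dt\stackrel{p}{\to}\Acov .\]
Put $\hat V(A)=\vec(A)^\top\widehat{\Acov}\,\vec(A)$. If $V(A)>0$ almost surely, then
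\[n^{1/4}\,\hat V(A)^{-1/2}\tr\big(A(\hat\bC_n-\bC_n)\big)\stackrel{st}{\longrightarrow}N(0,1).\]
\end{prop}

\section{Optimality under Stochastic Volatility\label{sec:4}}
\subsection{The Local Asymptotic Minimax Bound}
Fix the noise laws and processes $(\mu,\sigma,\lambda)$ with the properties required of the limits in Assumptions \ref{A1} and \ref{A2}. Call a sequence of models \emph{admissible} if it satisfies Assumptions \ref{A1}--\ref{A3} with these laws and limits. Let $\mathcal N$ be standard normal and independent of $\F$.

\begin{theorem}\label{lower}
Let $A$ be symmetric, and let $\mathcal L:\R\to[0,1]$ be continuous, even and non-decreasing on $[0,\infty)$. For any estimators $\tilde\vartheta_n$, which may depend on the noise laws, there is an admissible sequence along which
\[\liminf_{n\to\infty}\E\,\mathcal L\big(n^{1/4}(\tilde\vartheta_n-\tr(A\bC_n))\big)\ge\E\,\mathcal L\big(V(A)^{1/2}\mathcal N\big).\]
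\end{theorem}
By Theorem \ref{upper}, the risk of $\tr(A\hat\bC_n)$ converges to the right-hand side along every admissible sequence. The right-hand side is therefore the exact minimax value, and not knowing the noise laws costs nothing.

\begin{remark}(Meaning of the bound.) In the least favourable models the volatility is piecewise constant and the times are piecewise equidistant. If $(\mu,\sigma,\lambda)$ is a non-random constant, a single piece suffices. The bound is nonparametric. It does not exclude gains from a known link between times and volatility, and it does not decide the conjecture of \citet{Ogihara} on parametric diffusion models.
\end{remark}

\subsection{Singular Volatility Matrices\label{sec:sing}}
Formula \eqref{VA} extends to singular $\Sigma$ through $\Sigma\#\bH=\lim_{\varrho\downarrow0}(\Sigma+\varrho E_d)\#\bH$. This value can always be approached. Add an independent Brownian motion with covariance $\varrho E_d$ to the observations and subtract $\varrho TE_d$ from the estimate. Theorem \ref{upper} then applies with $\Sigma+\varrho E_d$, without any condition on $(\Sigma^n)^{-1}$. Exact attainment, however, can fail for every estimator.

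\begin{prop}\label{sing}
Let $T=1$, $d=2$ and $t_i=i/n$, with standard normal noise. Let $\mu=0$ and $\sigma=\diag(1,0)$, so that \eqref{VA} vanishes for the entry $\bC_n^{(12)}$. No estimators $\tilde\vartheta_n$ satisfy $n^{1/4}(\tilde\vartheta_n-\bC_n^{(12)})\stackrel{p}{\to}0$ along all sequences with $(\mu^n,\sigma^n)\to(\mu,\sigma)$ uniformly.
\end{prop}

\section{An Application to Conditional Independence Testing\label{sec:5}}
Let $d=3$. To test whether the covariation of the first two coordinates is explained by the third, \citet{BM} consider the hypothesis $\mathfrak T(\bC_n)=0$, where $\mathfrak T(\bC)=\bC^{(13)}\bC^{(23)}-\bC^{(12)}\bC^{(33)}$. The differential of $\mathfrak T$ is $\tr(A(\bC)\,d\bC)$ with
\[A(\bC)=\frac12\begin{pmatrix}0&-\bC^{(33)}&\bC^{(23)}\\-\bC^{(33)}&0&\bC^{(13)}\\\bC^{(23)}&\bC^{(13)}&-2\bC^{(12)}\end{pmatrix}.\]
At $\bC=\int_0^T\Sigma_t\,dt$ this matrix is not zero. Hence $V(A(\bC))>0$ if all $\V_p$ are positive definite. Theorem \ref{upper}, Proposition \ref{feas} and the delta method give the following.
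\begin{cor}
If Assumptions \ref{A1}--\ref{A3} hold and all $\V_p$ are positive definite, then
\[n^{1/4}\,\hat V\big(A(\hat\bC_n)\big)^{-1/2}\big(\mathfrak T(\hat\bC_n)-\mathfrak T(\bC_n)\big)\stackrel{st}{\longrightarrow}N(0,1).\]
\end{cor}
The resulting test has the correct asymptotic level under rough volatility and heavy-tailed noise. Since $\sigma^n$ may vary with $n$, the corollary also gives its power against alternatives of order $n^{-1/4}$.

\appendix
\numberwithin{equation}{section}
\vspace*{.8cm}
\begin{center}\Large\textbf{APPENDIX: PROOFS}\end{center}

\section{Preliminaries}
Throughout, $c$ and $C$ are positive constants that may change from line to line.

\begin{lem}\label{lemV}
Let $\epsilon\sim F$ on $\R^r$ and $\mathcal R=\{v:\mathcal I(v)<\infty\}$.
\begin{enumerate}
\item[(i)] $\mathcal R$ is a linear space. There is a centred $\mathcal R$-valued score $s\in L^2(F)$ with
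\begin{align}\label{stein}\E[v^\top\nabla\varphi(\epsilon)]=\E[\varphi(\epsilon)\,v^\top s(\epsilon)],\qquad v\in\mathcal R,\ \varphi\in C_b^1 .\end{align}
The matrix $\V=\V(F)$ is the Moore--Penrose inverse of $\E[ss^\top]$, and its range is $\mathcal R$.
\item[(ii)] $F$ has a density $f$ with respect to a measure invariant under shifts in $\mathcal R$. In $L^2$ of that measure, $\|\sqrt{f(\cdot-v)}-\sqrt f\,(1+v^\top s/2)\|=o(|v|)$ as $v\to0$ in $\mathcal R$.
\item[(iii)] If $F$ has second moments, then $\V\le\cov(\epsilon)$, with equality if and only if $F$ is Gaussian.
\item[(iv)] Define $\V_{[K]}$ and $\Gamma$ as in \eqref{gmm}, using $G=\E D\phi(\epsilon)$ and $\Psi=\cov\phi(\epsilon)$. Then $\V_{[K]}\ge cK^{-2}E_r$, $\V\le\Gamma\Psi\Gamma^\top\le\V_{[K]}$, and $\V_{[K]}\downarrow\V$ as $K\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) $\mathcal I(v)$ is the squared norm of the functional $\varphi\mapsto\E[v^\top\nabla\varphi]$ with respect to the seminorm $(\var\varphi)^{1/2}$. Since $C_b^1$ is dense in $L^2(F)$, Riesz' theorem gives \eqref{stein} and $\mathcal I(v)=\E(v^\top s)^2$ on $\mathcal R$. The choice $\varphi(x)=\tanh(v^\top x)$ shows that $\mathcal I(v)>0$ for $v\ne0$. The formula for $\V$ follows from \eqref{info}.

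(ii) Let $\Pi$ be the orthogonal projection onto $\mathcal R$. Apply \eqref{stein} to products $\varphi_1(\Pi x)\varphi_2(x-\Pi x)$. Almost every conditional law of $\Pi\epsilon$ given $\epsilon-\Pi\epsilon$ then has distributional gradient equal to $-s$ times itself. It therefore has a Lebesgue density $f$ on $\mathcal R$ with weak derivative $\nabla\sqrt f=-s\sqrt f/2$. Take the product of Lebesgue measure on $\mathcal R$ and the law of $\epsilon-\Pi\epsilon$ as the reference measure. The claim follows from the continuity of translations in $L^2$.

(iii) Now \eqref{stein} extends to linear functions, so $\E[\epsilon s^\top]=\Pi$ and $\cov(\epsilon-\V s)=\cov(\epsilon)-\V$. If this vanishes, \eqref{stein} gives $\E[e^{i\omega^\top\epsilon}(\epsilon-\E\epsilon)]=i\V\omega\,\E e^{i\omega^\top\epsilon}$, which characterizes a normal law. The converse is Gaussian integration by parts.

(iv) The first $r$ rows of $G$ form an invertible matrix, and
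\[v^\top\V_{[K]}^{-1}v=\max_{a\in\R^K}\big\{2a^\top Gv-a^\top\Psi a-|a|^2/K\big\}\le CK^2|v|^2 .\]
Every $\varphi\in C_b^1$ is, together with its gradient, a bounded pointwise limit of trigonometric polynomials with rational frequencies: cut off, periodize and take Fej\'er means. So the maximum increases to $\mathcal I(v)$. In $a^\top\V_{[K]}a=\max_v\{2a^\top v-v^\top\V_{[K]}^{-1}v\}$ the maximizers stay bounded. Maxima of a decreasing sequence of continuous functions on a compact set converge to the maximum of the limit, whence $\V_{[K]}\downarrow\V$.

Finally, $\Gamma(\Psi+K^{-1}E_K)\Gamma^\top=\V_{[K]}$ and $\Gamma G=E_r$. The first identity gives $\Gamma\Psi\Gamma^\top\le\V_{[K]}$. By the second, $\varphi=a^\top\Gamma\phi$ in \eqref{info} yields $\mathcal I(v)\ge2a^\top v-a^\top\Gamma\Psi\Gamma^\top a$, so $\V\le\Gamma\Psi\Gamma^\top$.
\end{proof}

The next lemma evaluates the stationary version of \eqref{ode}. Its constants do not involve $\bH^{-1}$, which is what allows infinite Fisher information. Fix a symmetric $A$. For $z=(e,u)\in\R^{2d}$ put $g=u-Ae$, and define $\Phi$ and the symmetric matrices $\Lambda$ and $Q$ by
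\begin{gather*}\Phi(v)=\exp\left(-v\begin{pmatrix}\kappa&0\\-\kappa^\top A&\kappa^\top\end{pmatrix}\right),\qquad\Lambda(\Sigma,N)=\begin{pmatrix}\Sigma+N&\Sigma A\\A\Sigma&A\Sigma A\end{pmatrix},\\ z^\top Q(\Sigma,N)z=u^\top\Sigma u+g^\top Ng .\end{gather*}

\begin{lem}\label{lemLQ}
Let $\Sigma,\bH>0$ with $\|\Sigma\|,\|\Sigma^{-1}\|,\|\bH\|\le C$. Put $P=\Sigma\#\bH$ and $\kappa=\Sigma P^{-1}$. Then $\kappa\bH\kappa^\top=\Sigma$ and $\|\Phi(v)\|\le Ce^{-cv}$ for $v\ge0$. If $0\le\bH'\le2\bH$ and $N=\kappa\bH'\kappa^\top$, then
\begin{align}\label{cost}\int_0^\infty\tr\big(Q(\Sigma,N)\Phi(v)\Lambda(\Sigma,N)\Phi(v)^\top\big)\,dv=2\tr(A\Sigma AP)+O\big(\|\bH'-\bH\|^{1/2}\big).\end{align}
\end{lem}
\begin{proof}
Choose $B$ with $B\Sigma B^\top=E_d$ and $B\bH B^\top$ diagonal. Both $B$ and $B^{-1}$ are bounded. Substituting $Be$, $B^{-\top}u$ and $B^{-\top}AB^{-1}$ for $e$, $u$ and $A$, we may assume $\Sigma=E_d$, $P=\diag(a_i)$, $\bH=P^2$ and $\kappa=P^{-1}$, with $1/a_i\ge2c$. The diagonal blocks of $\Phi(v)$ equal $e^{-v\kappa}$. The entries of its lower left block are $A_{ik}\int_0^va_i^{-1}e^{-(v-x)/a_i}e^{-x/a_k}dx$, of modulus at most $2|A_{ik}|e^{-cv}$. This proves the first two claims.

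The left-hand side of \eqref{cost} equals $\E[|u|^2+g^\top Ng]$ for the stationary solution of
\[de=-\kappa e\,dt+dB_1-dB_2,\qquad du=-\kappa g\,dt+A\,dB_1 ,\]
where $B_1,B_2$ are independent Brownian motions with covariances $E_d$ and $N$. Put $N'=N-E_d$ and $\varrho=\|\bH'-\bH\|$. Then
\begin{align}\label{Nprime}|N'_{ik}|\le\min\{1,\varrho/(a_ia_k)\}\le\big(\varrho/(a_ia_k)\big)^{1/2}.\end{align}
We have $|u|^2+g^\top Ng=2u^\top g+|Ae|^2+g^\top N'g$. Stationarity of $u^\top Pu$ gives $2\E[u^\top g]=\tr(APA)$. Moreover,
\[\E[e_ie_k]=(2\delta_{ik}+N'_{ik})\frac{a_ia_k}{a_i+a_k}=P_{ik}+O(\varrho^{1/2}),\]
so $\E|Ae|^2=\tr(APA)+O(\varrho^{1/2})$.

By \eqref{Nprime}, it remains to show $\E g_i^2\le Ca_i$. The stationary covariance is linear and monotone in the covariance of $(B_1,B_2)$, and $N\le2E_d$. So it suffices to take $N=E_d$, in which case $\E[ee^\top]=P$. From $dg=(A\kappa e-\kappa g)\,dt+A\,dB_2$ we get $\kappa\E[ge^\top]+\E[ge^\top]\kappa=A\kappa P-A=0$, hence $\E[ge^\top]=0$. Then $\kappa\E[gg^\top]+\E[gg^\top]\kappa=A^2$, and $\E g_i^2=a_i(A^2)_{ii}/2$.
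\end{proof}

\section{Proofs of Section \ref{sec:3}}
\subsection{Proof of Theorem \ref{upper}}
Fix a symmetric $A$. We write $\Ot(a_n)$ for variables whose $L^r$ norm is at most $C_{r,\alpha}n^\alpha a_n$ for all $r<\infty$ and $\alpha>0$, uniformly in all indices. The maximum of polynomially many such variables is again $\Ot(a_n)$. The quantities $\sqrt n\,\ell$, $n^{1/4}/m$, $n^{1/4}b$ and $n^{-1/2}/b$ all tend to zero at polynomial rates.

\medskip\noindent\emph{Step 0: Localization.} For $L\ge2$, let $\Omega_{n,L}$ be the event that the suprema in Assumptions \ref{A1} and \ref{A2} are at most $L$. At all times where the bound on the coefficients fails, replace $(\mu^n,\sigma^n)$ by $(0,(E_d,0))$. For $(k-1)m<i\le km$, replace $t_i$ recursively by $\min\{\max(t_i,t_{i-1}),\tau_{k-1}+L\ell\}$, and raise $\tau_k=t_{km}$ to $\tau_{k-1}+\ell/L$ if it is smaller. These are again stopping times, and ties within a block do no harm. Now all bounds hold surely, and on $\Omega_{n,L}$ nothing has changed up to time $T$.

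Moment bounds below refer to this modified model. The convergence assumptions are used only on $\Omega_{n,L}$. Accordingly, in Steps 1--5, $o_\P(1)$ is understood after multiplication by $\1_{\Omega_{n,L}}$.

Let $(\G_t)$ be the usual augmentation of the filtration generated by $\F_t$ and the errors of all blocks completed by time $t$. Every $(\F_t)$-martingale is a $(\G_t)$-martingale, because the errors are independent of $\F$.

\medskip\noindent\emph{Step 1: The block statistics.} Fix $p$ and suppress it. Moving a constant from the noise to $X_0$, we may assume $\E\tanh\epsilon_i=0$. In each coordinate, implicit differentiation with $w_i=\tanh'(y_i-\Theta_0)$ gives
\[D\Theta_0[v]=\frac{\sum_iw_iv_i}{\sum_iw_i},\qquad D^2\Theta_0[v,v]=\frac{\sum_i\tanh''(y_i-\Theta_0)\,(v_i-D\Theta_0[v])^2}{\sum_iw_i}.\]
Since $|\tanh''|\le2\tanh'$, these are bounded by $\max_i|v_i|$ and $2\max_i|v_i|^2$. Let $\mathbf e_k$ be the vector of errors in block $k$. As $\pm\E\tanh(\epsilon_i\mp x)\le-cx$ for $0\le x\le1$, Hoeffding's inequality gives
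\begin{align}\label{hoeff}\P(|\Theta_0(\mathbf e_k)|>x)\le Ce^{-cmx^2},\qquad0\le x\le1 .\end{align}
Therefore $\max_{i\le m}|\hat\epsilon_i-\epsilon_i|=O_\P(m^{-1/2}+\ell^{1/2})=O_\P(m^{-1/2})$. The population matrices in \eqref{gmm} and the inverses taken there are bounded by powers of $K$. So $\|\hat\Gamma-\Gamma\|+\|\hat\V-\V_{[K]}\|\le m^{-1/3}$ with probability tending to one. When this fails, replace $(\hat\Gamma,\hat\V)$ by $(\Gamma,\V_{[K]})$.

For $k\ge2$ define
\[\rho_k=\bar Y_k-X_{\tau_{k-1}}-\Theta(\mathbf e_k),\qquad\xi_k=\Theta(\mathbf e_k)\1\{|\Theta_0(\mathbf e_k)|\le1\}-\mathfrak c ,\]
where $\mathfrak c$ centres $\xi_k$ given $\hat\Gamma$ and does not depend on $k$. By \eqref{hoeff}, with probability tending to one all relevant indicators equal one. We may thus replace $\bar Y_k$ by
\begin{align}\label{block}\bar Y_k=\mathfrak c+X_{\tau_{k-1}}+\xi_k+\rho_k .\end{align}
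The shift $\mathfrak c$ is $\G_b$-measurable and does not affect increments. From time $b$ on we absorb it into $X$.

Taylor's formula, $\Gamma G=E_{d_p}$ and \eqref{hoeff} give, uniformly in the value of $\hat\Gamma$,
\begin{align*}\Theta(\mathbf e_k)&=\frac1m\sum_i\hat\Gamma\phi(\epsilon_i)+\Big(E_{d_p}-\frac1m\sum_i\hat\Gamma D\phi(\epsilon_i)\Big)\Theta_0(\mathbf e_k)+O\big(K^C|\Theta_0(\mathbf e_k)|^2\big),\\
\xi_k&=\frac1m\sum_i\Gamma\big(\phi(\epsilon_i)-\E\phi(\epsilon_i)\big)+\Ot(m^{-5/6}).\end{align*}
Given $\F$ and the first blocks, the $\xi_k^{(p)}$ are independent and centred, and they are $\Ot(m^{-1/2})$. Write their conditional covariance as $\U_p/m$. Then $\U_p=\Gamma\Psi\Gamma^\top+\Ot(m^{-1/3})$ with a non-random error bound. By Lemma \ref{lemV}(iv), uniformly on the probability space and for large $n$,
\begin{align}\label{UV}\U_p\to\V_p,\qquad\hat\V_p\to\V_p,\qquad\hat\V_p\ge cK^{-2}E_{d_p},\qquad\U_p\le2\hat\V_p .\end{align}

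By translation equivariance, $\rho_k=\Theta(\mathbf e_k+v)-\Theta(\mathbf e_k)$ with $v_i=X_{t_i}-X_{\tau_{k-1}}$. The first two derivatives of $\Theta$ are bounded by $CK^C$ with respect to the maximum norm. Equivariance and exchangeability show that each partial derivative $\partial_i\Theta(\mathbf e_k)$ has conditional mean $E_{d_p}/m$. So, given $\F\vee\G_{\tau_{k-1}}$, the mean of $\rho_k$ is $m^{-1}\sum_iv_i+O(K^C\max_i|v_i|^2)$. Optional stopping and the Burkholder--Davis--Gundy inequality yield
\begin{align}\label{rho}\big|\E[\rho_k\,|\,\G_{\tau_{k-1}}]\big|\le CK^C\ell,\qquad\E\big[|\rho_k|^r\,\big|\,\G_{\tau_{k-1}}\big]^{1/r}\le C_rK^C\ell^{1/2}.\end{align}
The first bound is the reason why endogenous times cause no bias. Let $\xi_t^-$ have $p$th part $\xi_k^{(p)}$ on $[\tau_k^{(p)},\tau^{(p)}_{k+1})$. Then
\begin{align}\label{Yminus}\sup_{b\le t\le T}|Y_t^--X_t-\xi_t^-|=\Ot(\ell^{1/2}),\qquad\sup_{b\le t\le T}|Y_t^--X_t|=\Ot(m^{-1/2}).\end{align}

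\medskip\noindent\emph{Step 2: The pilots.} Let $t\in I_j$. With $X$ in place of $Y^-$, the matrix $\hat\Sigma_t$ would equal $b^{-1}\int_{I_{j-1}}\Sigma_v^n\,dv+\Ot(\nu^{-1/2})$. By \eqref{Yminus}, using $Y^-$ adds $\Ot((\nu/(bm))^{1/2})=\Ot(\nu^{-1/2})$. So with probability tending to one all $\hat\Sigma_t$ have their eigenvalues in $[1/(2L),2L]$. We replace any exception by $E_d$. Similarly, $\hat\lambda_t^{(p)}$ is the average of $1/D^{(p)}$ over $I_{j-1}$ up to $O(\ell/b)$. Lagged bin averages are contractions on $L^1$ and converge strongly to the identity. Hence
\begin{align}\label{pilot}\int_{T_0}^{T_1}\Big(\|\hat\Sigma_t-\Sigma_t\|+\sum_p|\hat\lambda_t^{(p)}-\lambda_t^{(p)}|\Big)dt=o_\P(1).\end{align}
Lemma \ref{lemLQ} applies to $(\hat\Sigma_t,\hat\bH_t)$, and $\|\kappa_t\|\le CK$ by \eqref{UV}. Put
\[N_t=\sum_pD_t^{(p)}\kappa_t\U_p\kappa_t^\top,\qquad\hat N_t=\sum_p\kappa_t\U_p\kappa_t^\top/\hat\lambda_t^{(p)},\qquad\varrho_t=\|\Sigma_t^n-\hat\Sigma_t\|+\|N_t-\hat N_t\| .\]
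By \eqref{UV}, $\kappa_t\U_p\kappa_t^\top\le C\kappa_t\hat\bH_t\kappa_t^\top=C\hat\Sigma_t$. Thus $N_t$, $\hat N_t$ and $\varrho_t$ are bounded by a constant, and $\int_{T_0}^{T_1}\varrho_t\,dt=o_\P(1)$.

\medskip\noindent\emph{Step 3: The tracking errors.} Put $e=X-\hat X$, $u=AX-S$, $g=u-Ae=A\hat X-S$ and $z=(e,u)$. By \eqref{ode},
\[de=-\sqrt n\,\kappa e\,dt+dX-\sqrt n\,\kappa(Y^--X)\,dt,\qquad du=-\sqrt n\,\kappa^\top g\,dt+A\,dX .\]
Let $\delta=n^{-1/2}\log^2n$. For $t\in I_j$ write $t'=\max(jb,t-\delta)$ and $\Phi_{t,v}=\Phi(\sqrt n(t-v))$, where $\Phi$ is formed with the $\G_{jb}$-measurable matrix $\kappa_{jb}$. Define
\begin{gather*}\tilde z_t=\int_{t'}^t\Phi_{t,v}\binom{E_d}{A}\sigma_v^n\,dW_v-\sum_p\ \sum_{k:\,t'<\tau_k^{(p)}\le t}w_k^{(p)}\xi_k^{(p)},\\ w_k^{(p)}=\sqrt n\int_{\tau_k^{(p)}}^{\tau_{k+1}^{(p)}\wedge t}\Phi_{t,v}\binom{\kappa_t}{0}dv .\end{gather*}
Variation of constants gives
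\begin{align}\label{voc}z_t=\Phi_{t,t'}z_{t'}+\tilde z_t+\Ot(\ell^{1/2}).\end{align}
The remainder contains the drift, which is $O(n^{-1/2})$, and the first error in \eqref{Yminus}. It also contains one omitted block per group, of size $\Ot(\sqrt n\,\ell\,m^{-1/2})=\Ot(\ell^{1/2})$.

Given $\F\vee\G_{t'}$, the stochastic integral and the weights in $\tilde z_t$ are fixed, while the $\xi_k^{(p)}$ are independent and centred. Over one block $\Phi_{t,v}$ varies by $\Ot(\sqrt n\,\ell)$, and $n\ell/m=1$. Hence the conditional covariance of the sum is $\int_{t'}^t\Phi_{t,v}\Lambda(0,N_v)\Phi_{t,v}^\top dv+\Ot(\ell)$, which is at most $Cn^{-1/2}$ in norm. With the It\^o isometry we obtain $\E[\tilde z_t\,|\,\G_{t'}]=0$ and
\begin{align}\label{mom}\E[\tilde z_t\tilde z_t^\top-\Xi_t\,|\,\G_{t'}]=\Ot(\ell),\qquad\Xi_t=\int_{t'}^t\Phi_{t,v}\Lambda(\Sigma_v^n,N_v)\Phi_{t,v}^\top\,dv .\end{align}
Also $m^{-2}\sum\|w_k^{(p)}\|^4=\Ot(m^{-2}(\sqrt n\,\ell)^3)=o(n^{-1})$. The inequalities of Burkholder--Davis--Gundy and Rosenthal therefore give
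\begin{align}\label{four}\tilde z_t=\Ot(n^{-1/4}),\qquad\E|\tilde z_t|^4\le Cn^{-1}.\end{align}

Let $\mathcal T$ be the set of $t\in[T_0,T_1]$ with $t'=t-\delta$. On $\mathcal T$, $\|\Phi_{t,t'}\|$ is smaller than any power of $n$. Iterate \eqref{voc}, starting from $z_{T_0}=\Ot(m^{-1/2})$. This gives $z_t=\Ot(m^{-1/2})$ on $[T_0,T_0+\delta]$ and $z_t=\Ot(n^{-1/4})$ afterwards. Consequently
\begin{align}\label{crude}z_t=\tilde z_t+\Ot(\ell^{1/2})\ \text{ on }\mathcal T,\qquad\sqrt n\int_{[T_0,T_1]\setminus\mathcal T}|z_t|^2dt=\Ot\Big(\frac\delta b+\frac1m\Big).\end{align}
Since $\dot S=\sqrt n\,\kappa^\top g$ and $\beta>1/4$, we also have
\begin{align}\label{Sdot}\int_{T_0}^{T_1}|\dot S_t|^r\,dt=\Ot(n^{r/4}),\qquad1\le r\le4 .\end{align}

\medskip\noindent\emph{Step 4: Two laws of large numbers.} We claim that
\begin{gather}\label{lln1}4\sqrt n\int_{T_0}^{T_1}z_t^\top Q(\Sigma_t^n,N_t)z_t\,dt=V(A)+o_\P(1),\\
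\label{lln2}\sup_{T_0\le t\le T_1}\Big|n^{1/4}\int_{T_0}^tu_v^\top\chi_v^n\,dv\Big|=o_\P(1)\quad\text{if }\chi^n\stackrel{p}{\to}\chi\text{ in }L^2[0,T].\end{gather}
We use the following fact. Let $\zeta_t$ be $\G_{t+\delta}$-measurable with $\E[\zeta_t\,|\,\G_{t-\delta}]=0$ and $\E\zeta_t^2\le C$. Values more than $2\delta$ apart are then orthogonal, so the integral of $\zeta$ over any non-random subset of $[0,T]$ is $O_\P(\delta^{1/2})$.

By \eqref{four} and \eqref{crude} we may replace $z$ by $\tilde z$ in \eqref{lln1} and integrate over $\mathcal T$ only. Replacing $Q(\Sigma_t^n,N_t)$ by $\hat Q_t=Q(\hat\Sigma_t,\hat N_t)$ costs at most $C(\int\varrho_t^2dt)^{1/2}(n\int|\tilde z_t|^4dt)^{1/2}=o_\P(1)$. Next apply the fact above to the conditionally centred version of $\sqrt n\tr(\hat Q_t(\tilde z_t\tilde z_t^\top-\Xi_t))$. By \eqref{mom}, we may then replace $\tilde z_t\tilde z_t^\top$ by $\Xi_t$. Within $\Xi_t$, replacing $\Lambda(\Sigma_v^n,N_v)$ by $\Lambda(\hat\Sigma_t,\hat N_t)$ costs at most $C\int\varrho_v\,dv$, by the decay of $\Phi$ and Fubini's theorem. Finally use \eqref{cost} with $\bH'=\sum_p\U_p/\hat\lambda_t^{(p)}$, and \eqref{UV}. The left-hand side of \eqref{lln1} becomes
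\[8\int_{T_0}^{T_1}\tr(A\hat\Sigma_tA\hat P_t)\,dt+o_\P(1).\]
Now \eqref{lln1} follows from \eqref{UV}, \eqref{pilot} and the continuity of $\Sigma\#\bH$ on $\{\Sigma>0,\ \bH\ge0\}$.

The same fact, applied to $n^{1/4}\tilde z_t$, gives $n^{1/4}\int_{[T_0,t\wedge T_1]}u_v\,dv=o_\P(1)$ for each fixed $t$. Moreover, $\sqrt n\int|u_v|^2dv=O_\P(1)$. By the Cauchy--Schwarz inequality the convergence is uniform in $t$, and approximating $\chi$ by step functions proves \eqref{lln2}.

\medskip\noindent\emph{Step 5: Reduction to a martingale.} Subtracting \eqref{ito} from \eqref{est} gives
\[\tr\big(A(\hat\bC_n-\bC_n)\big)=2\int_{T_0}^{T_1}u^\top dX+2\int_{T_0}^{T_1}(Y^+-X)^\top dS+\Big[e^\top Ae-2u^\top e\Big]_{T_0}^{T_1}+O(b).\]
The bracket is $\Ot(1/m)$. The drift in the first integral is $o_\P(n^{-1/4})$ by \eqref{lln2}. Keep $S$ constant outside $[T_0,T_1]$, and write $\Delta_kS=S_{\tau_k}-S_{\tau_{k-1}}$ for the part belonging to a given group. By \eqref{block} and integration by parts, this group contributes to $\int(Y^+-X)^\top dS$ the amount
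\[\sum_k\int_{\tau_{k-1}}^{\tau_k}(S_t-S_{\tau_{k-1}})^\top dX_t+\sum_k(\Delta_kS)^\top\rho_{k+1}+\sum_k(\Delta_kS)^\top\xi_{k+1}.\]
Here $\Delta_kS$ is $\G_{\tau_k}$-measurable. By \eqref{rho}, the first two sums have compensators bounded by $CK^C\ell\int|\dot S|$. Their martingale parts have second moments bounded by $CK^C\ell^2\,\E\int|\dot S|^2$. By \eqref{Sdot}, both sums are $O_\P(n^{\alpha}\ell\,n^{1/4})$ for every $\alpha>0$, hence $o_\P(n^{-1/4})$. Thus
\begin{gather}\label{mart}n^{1/4}\tr\big(A(\hat\bC_n-\bC_n)\big)=M_T+o_\P(1),\qquad M=M^W+M^\xi,\\
\notag M_t^W=2n^{1/4}\int_0^t\1_{[T_0,T_1]}u^\top\sigma^n\,dW,\qquad M_t^\xi=2n^{1/4}\sum_p\sum_{k:\,\tau_{k+1}^{(p)}\le t}(\Delta_kS^{(p)})^\top\xi_{k+1}^{(p)}.\end{gather}
The process $M^\xi$ is a martingale also in the filtration $(\F\vee\G_t)$. By H\"older's inequality and \eqref{Sdot},
\begin{align}\label{jumps}\E\sum_t(\Delta M_t)^4=\Ot(n\cdot m^{-2}\cdot\ell^3n)=\Ot(\ell).\end{align}
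So $[M^\xi]_T$ differs by $o_\P(1)$ from the sum of conditional variances $4\sqrt n\,m^{-1}\sum_{p,k}(\Delta_kS)^\top\U_p\Delta_kS$.

We compare this sum with $4\sqrt n\int g_t^\top N_tg_t\,dt$. On a block inside one bin, the two differ only in that $g$ is replaced by its block average. As $\dot g=\Ot(\sqrt{n/m})$, Poincar\'e's inequality bounds the total difference by $\Ot(\sqrt n\,\ell^2n/m)=\Ot(\sqrt n\,\ell)$. The other blocks lie within $L\ell$ of a bin endpoint and contribute $\Ot(\ell/b+\sqrt n\,\ell/m)$. Adding $[M^W]_T=4\sqrt n\int u^\top\Sigma^nu\,dt$ and using \eqref{lln1}, we get
\begin{align}\label{qv}[M]_T=V(A)+o_\P(1).\end{align}

\medskip\noindent\emph{Step 6: Stable convergence.} Let $L=L_n\to\infty$ so slowly that \eqref{lln2}, \eqref{mart} and \eqref{qv} remain true and the left-hand side of \eqref{jumps} still tends to zero. Since $\P(\Omega_{n,L_n})\to1$, these statements now hold without restriction. They are conditions of the type in \citet{Jacod}. As our filtration depends on $n$, we conclude directly, by the method of \citet{McLeish}.

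Write $V=V(A)$, fix $R>0$, and stop $M$ when $[M]$ first reaches $R$. Let $\mathcal E$ be the stochastic exponential of $iM$. Then $|\mathcal E_t|^2\le e^R(1+\sup_v(\Delta M_v)^2)$, which is bounded in $L^1$. By \eqref{jumps} and \eqref{qv}, $\mathcal E_T=\exp(iM_T+V/2)+o_\P(1)$ on $\{V<R\}$, and on this event the stopping is asymptotically immaterial.

Let $Z$ be bounded and $\F$-measurable. We may take it $\F_T$-measurable, since the observations depend on $\F$ only through $\F_T$. Put $Z_t=\E[Ze^{-V/2}\1_{\{V<R\}}\,|\,\F_t]$. Then $d\langle Z,W\rangle_t=\chi_t\,dt$ with $\chi\in L^2[0,T]$. The integral $\int\mathcal E_-\,dM^\xi$ is centred given $\F$, and $\mathcal E$ is a martingale. Therefore
\[\E[Z_T\mathcal E_T]-\E Z_T=i\,\E\int_0^T\mathcal E_t\,d\langle Z,M^W\rangle_t=i\,\E\big[\mathcal E_T\langle Z,M^W\rangle_T\big].\]
The last bracket tends to zero in probability, by \eqref{lln2} with $\chi^n=\sigma^n\chi$. Its square is at most $R\langle Z\rangle_T$, so it also tends to zero in $L^2$. Hence $\E[Z\1_{\{V<R\}}e^{iM_T}]\to\E[Z\1_{\{V<R\}}e^{-V/2}]$. Let $R\to\infty$. Since $A$ was arbitrary, \eqref{mart} and \eqref{VA} prove the theorem.\hfill$\Box$

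\subsection{Proof of Proposition \ref{feas}}
Consistency follows from \eqref{UV}, \eqref{pilot}, the boundedness of the pilots and the continuity of the geometric mean. The second claim then follows from the stable convergence in Theorem \ref{upper}.\hfill$\Box$

\section{Proofs of Section \ref{sec:4}}
\subsection{Proof of Theorem \ref{lower}}
In Steps 1--3, $(\mu,\sigma,\lambda)$ is non-random and piecewise constant. Take $X_0=0$, and observe group $p$ whenever $n\int_0^t\lambda^{(p)}_v\,dv$ is a positive integer. The drift is known and can be subtracted. For $\theta\in\R$ consider the volatility
\begin{align}\label{alt}\sigma_t^{n,\theta}=(E_d+\theta n^{-1/4}h_t)\,\sigma_t,\qquad h_t=P_tA .\end{align}
Write $V=V(A)$. The target $\vartheta_\theta=\tr(A\bC_n)$ satisfies $n^{1/4}(\vartheta_\theta-\vartheta_0)\to\theta V/4$. Let $s_p$ and $\mathcal R_p$ be as in Lemma \ref{lemV}, let $\mathcal R=\bigoplus_p\mathcal R_p$, and let $\Pi$ be the orthogonal projection onto $\mathcal R$. Since $P\Sigma^{-1}P=\bH$, the range of $h_t$ lies in $\mathcal R$.

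\medskip\noindent\emph{Step 1: Local asymptotic normality.} Fix $R>0$. Cut each interval of constancy into equal windows of length $(R+o(1))n^{-1/2}$, and suppress the $o(1)$ in the notation. Reveal $X$ at all endpoints, which can only help the statistician. The data then split into independent parts, two for each window. One is the Gaussian increment of $X$. After scaling it forms a fixed smooth family in $a=\theta n^{-1/4}$, with Fisher information at most $C$, where $C$ does not depend on $R$. The other consists of the observations minus the linear interpolation of $X$:
\[Y_i^{(p)}=n^{-1/4}\big((E_d+ah)\,x(v_i^{(p)})\big)^{(p)}+\epsilon_i^{(p)} .\]
Here $x$ is a Brownian bridge on $[0,R]$ with covariance matrix $\Sigma$, and the $v_i^{(p)}$ have spacing $1/(\lambda^{(p)}\sqrt n)$. The limits below hold along any sequence of windows in one interval of constancy, and hence uniformly over windows.

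Let $q_a$ be the joint density of $(x,Y)$. Under $a=0$ put
\[Z=n^{-1/4}\sum_{p,i}s_p(\epsilon_i^{(p)})^\top h\,x(v_i^{(p)}).\]
Given $x$, the parameter shifts the errors by vectors in $\mathcal R$ whose squared lengths sum to at most $Ca^2\|x\|_\infty^2$. Split each shifted root density into its projection on the unshifted one and an orthogonal part, and expand the product. The terms with two or more orthogonal factors have total squared norm $O(a^4\|x\|_\infty^4)$. By Lemma \ref{lemV}(ii), the other terms equal the unshifted product times $1+aZ/2$, up to $o(a)$ in norm. The whole squared error is at most $Ca^2\|x\|_\infty^2$. So dominated convergence gives
\[\big\|\sqrt{q_a}-\sqrt{q_0}\,(1+aZ/2)\big\|^2=o(a^2).\]
Splitting $s_p$ into a bounded part and a part small in $L^2$, both centred, shows that $Z^2$ is uniformly integrable.

Let $\bar q_a$ be the density of $Y$, and let $\bar Z=\E[Z|Y]$. The marginal of $q_0(1+aZ/2)^2$ is $\bar q_0\,\big((1+a\bar Z/2)^2+a^2\var(Z|Y)/4\big)$. The square root of the last factor differs from $1+a\bar Z/2$ by at most $3\min(\varsigma,\varsigma^2)$, where $\varsigma^2=a^2\E[Z^2|Y]$. By uniform integrability this is $o(a)$ in $L^2$. Taking marginals decreases Hellinger distances, so
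\[\big\|\sqrt{\bar q_a}-\sqrt{\bar q_0}\,(1+a\bar Z/2)\big\|^2=o(a^2).\]
There are $O(\sqrt n)$ windows. The squared remainders therefore sum to $o(1)$, and the scores $n^{-1/4}\bar Z$ satisfy Lindeberg's condition. These are the conditions of Le Cam's expansion for independent observations, cf.\ the proof of Theorem 7.2 in \citet{vdV}. Along any subsequence on which the total variance of the scores converges to some $I$, the log-likelihood ratio under $\theta=0$ is thus
\begin{align}\label{lan}\theta\Delta_n-\theta^2I/2+o_\P(1),\qquad\Delta_n\stackrel{d}{\to}N(0,I).\end{align}

\medskip\noindent\emph{Step 2: The information.} We show that
\begin{align}\label{Ibound}I\le V/16+C/R .\end{align}
Work in one window, with $a=0$. Expand $x=\sum_{j\ge1}\psi_jx_j$, where $\psi_j(v)=\sqrt{2/R}\,\sin(\omega_jv)$, $\omega_j=\pi j/R$, and the $x_j\sim N(0,\omega_j^{-2}\Sigma)$ are independent. Then
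\[Z=\sum_j\zeta_j^\top hx_j,\qquad\zeta_j=n^{-1/4}\sum_{p,i}\psi_j(v_i^{(p)})\,s_p(\epsilon_i^{(p)}).\]
The $\zeta_j$ are independent of $x$. They converge jointly to independent $N(0,\bH^+)$ vectors, where $\bH^+$ is the Moore--Penrose inverse. We shall subtract from $Z$ variables with conditional mean zero given $Y$. The variance of what remains bounds $\E\bar Z^2$.

For $w\in\mathcal R$, let $\partial_w$ be the derivative in the direction that moves $x_j$ by $w$ and each $\epsilon_i^{(p)}$ by $-n^{-1/4}\psi_j(v_i^{(p)})w^{(p)}$. This direction leaves $Y$ unchanged. Put $\eta_j=\Pi\,\omega_j^2\Sigma^{-1}x_j-\zeta_j$. Gaussian integration by parts and \eqref{stein} give
\begin{align}\label{null}\E\big[\varphi\,w^\top\eta_j-\partial_w\varphi\,\big|\,Y\big]=0\end{align}
whenever $\varphi$ is a linear function of $x_j$ plus a $C_b^1$ function of the errors.

To choose $\varphi$, first let $\zeta_j$ have its Gaussian limit law. The vector $y_j=x_j+\bH\zeta_j$ has covariance $B_j=\omega_j^{-2}\Sigma+\bH$. It is independent of $\eta_j$, because $\cov(\eta_j,y_j)=\Pi-\bH^+\bH=0$. The pair $(y_j,\eta_j)$ is non-degenerate on $\R^d\times\mathcal R$ and hence determines $(x_j,\zeta_j)$ linearly. So $x_j$ and $\zeta_j$ differ from their regressions on $y_j$, which are $\omega_j^{-2}\Sigma B_j^{-1}y_j$ and $\Pi B_j^{-1}y_j$, by linear functions of $\eta_j$. As $\Pi h=h$, there is a linear map $g_j$ into $\mathcal R$ such that, identically on $\R^d\times\mathcal R$,
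\[\zeta_j^\top hx_j-\eta_j^\top g_j(x_j,\zeta_j)=\omega_j^{-2}y_j^\top B_j^{-1}h\Sigma B_j^{-1}y_j .\]
Under the Gaussian law the right-hand side has variance $\iota(\omega_j)$, where
\[\iota(\omega)=\tfrac12\tr\Big(\big((\Sigma+\omega^2\bH)^{-1}(h\Sigma+\Sigma h^\top)\big)^2\Big).\]

Return to finite $n$. Choose centred $\mathcal R_p$-valued functions $\tilde s_p\in C_b^1$ within $\varrho$ of $s_p$ in $L^2(F_p)$, and define $\tilde\zeta_j$ with them. Apply \eqref{null} to the coordinates of $g_j(x_j,\tilde\zeta_j)$ in an orthonormal basis of $\mathcal R$. Each derivative term is a constant plus $n^{-1/2}$ times a sum of $O(\sqrt n)$ bounded independent variables, so its variance tends to zero. For fixed $j_0$ we obtain
\[\E\bar Z^2\le\var\Big(Z-\sum_{j\le j_0}\eta_j^\top g_j(x_j,\tilde\zeta_j)\Big)+o(1).\]
The part of $Z$ with $j>j_0$ has second moment at most $C\sum_{j>j_0}\omega_j^{-2}$. In the rest, replacing each $\zeta_j$ by $\tilde\zeta_j$ costs at most $C(j_0)\varrho+o(1)$ in $L^2$. For the products of two sums this follows from
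\[\E\Big[\Big(\sum\alpha_i\Big)^2\Big(\sum\alpha_i'\Big)^2\Big]\le3\sum\E\alpha_i^2\sum\E\alpha_i'^2+\sum\E[\alpha_i^2\alpha_i'^2],\]
valid for independent centred pairs. What remains is a fixed polynomial in $(x_j,\tilde\zeta_j)_{j\le j_0}$. These variables have bounded moments of all orders, so its variance converges to the Gaussian value. Letting $n\to\infty$, then $\varrho\to0$ and then $j_0\to\infty$ gives $\limsup\E\bar Z^2\le\sum_j\iota(\omega_j)$.

In coordinates with $\Sigma=E_d$ and $P=\diag(a_i)$, $a_i\ge0$, we have
\[\iota(\omega)=\frac12\sum_{i,k}\frac{(a_i+a_k)^2A_{ik}^2}{(1+\omega^2a_i^2)(1+\omega^2a_k^2)}.\]
This decreases in $\omega$. For $a_i+a_k>0$, the reciprocal of the denominator has integral $\pi/(2(a_i+a_k))$ over $(0,\infty)$. Hence
\[\sum_j\iota(\omega_j)\le\frac R\pi\int_0^\infty\iota(\omega)\,d\omega=\frac R4\sum_{i,k}(a_i+a_k)A_{ik}^2=\frac R2\tr(A\Sigma AP).\]
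Summing over the windows, multiplying by $n^{-1/2}$ and adding the information in the increments proves \eqref{Ibound}.

\medskip\noindent\emph{Step 3: A Bayes bound on events.} Let $\mathsf p=N(0,R)$ be the prior. Write $\mathcal L_{n,\theta}=\mathcal L(n^{1/4}(\tilde\vartheta_n-\vartheta_\theta))$, and $\E_\theta$ for expectation when the data come from \eqref{alt}. We claim that for every $B\in\F$,
\begin{align}\label{bayes}\liminf_n\int\E_\theta[\1_B\mathcal L_{n,\theta}]\,\mathsf p(d\theta)\ge\P(B)\,\bar{\mathcal L}_R,\qquad\bar{\mathcal L}_R=\E\,\mathcal L\Big(\frac{V\mathcal N/4}{(V/16+(C+1)/R)^{1/2}}\Big).\end{align}
The data depend on $\F$ only through $X^0=\int\sigma\,dW$, so we may replace $\1_B$ by $\P(B|X^0)$. Up to an arbitrarily small error in $L^1$, this is a continuous function $\chi\in[0,1]$ of finitely many values of $X^0$. Evaluating that function at the nearest revealed values gives statistics $\chi_n$ that converge to $\chi$ in probability under each $\theta$. It suffices to prove \eqref{bayes} with $\chi_n$ and $\E\chi$ in place of $\1_B$ and $\P(B)$, along a subsequence on which \eqref{lan} holds.

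Put $\Lambda_n(\theta)=\exp(\theta\Delta_n-\theta^2I/2)\1\{|\Delta_n|\le r\}$, which is bounded for fixed $\theta$ and $r$. By \eqref{lan}, all statistics $f_n\in[0,1]$ satisfy
\begin{align}\label{change}\E_\theta f_n\ge\E_0[f_n\Lambda_n(\theta)]-o(1).\end{align}
The measure $\Lambda_n(\theta)\,\mathsf p(d\theta)$ is a multiple of a normal law with variance $(I+1/R)^{-1}$. Under a normal law the expectation of $\mathcal L$ is smallest when the mean is zero. Apply \eqref{change} to $\chi_n\mathcal L_{n,\theta}$, and use the uniform continuity of $\mathcal L$ and \eqref{Ibound}. This gives
\[\int\E_\theta[\chi_n\mathcal L_{n,\theta}]\,\mathsf p(d\theta)\ge\bar{\mathcal L}_R\int\E_0[\chi_n\Lambda_n(\theta)]\,\mathsf p(d\theta)-o(1).\]
Applying \eqref{change} to $1-\chi_n$ gives $\liminf\E_0[\chi_n\Lambda_n(\theta)]\ge\E\chi-\P(|N(\theta I,I)|>r)$. Let $r\to\infty$ to obtain \eqref{bayes}. Note that $\bar{\mathcal L}_R\to\E\mathcal L(V^{1/2}\mathcal N)$ as $R\to\infty$.

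\medskip\noindent\emph{Step 4: Random coefficients.} Suppose first that $(\mu,\sigma,\lambda)$ is elementary, that is, adapted, finitely valued and constant on the cells of a non-random partition. Define the times and \eqref{alt} by the same formulas. There is a finite partition of $\Omega$ on each of whose events the data and the target coincide with those of a non-random model. Sum \eqref{bayes} over these events, take $R$ large and truncate the prior. For every $\varrho>0$ there is then a constant $\bar\theta$ with
\begin{align}\label{elem}\liminf_n\sup_{|\theta|\le\bar\theta}\E_\theta\mathcal L_{n,\theta}\ge\E\,\mathcal L(V^{1/2}\mathcal N)-\varrho .\end{align}

In general there are non-random partitions such that the step processes formed from the values of $(\mu,\sigma,\lambda)$ at the left endpoints converge to it in $\P\otimes dt$-measure \citep[Chapter IX, \S5]{Doob}. Rounding their values gives elementary processes $(\mu_i,\sigma_i,\lambda_i)$ with the same limit, whose pathwise bounds are tight in $i$. Their variances $V_i$ converge to $V$ in probability.

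Apply \eqref{elem} to the $i$th process with $\varrho=1/i$, obtaining $\bar\theta_i$. Let $i=i(n)\to\infty$ slowly, and choose $|\theta_n|\le\bar\theta_i$ with risk at least $\E\mathcal L(V_i^{1/2}\mathcal N)-2/i$. If $i(n)$ grows slowly enough, then $\bar\theta_in^{-1/4}\sup\|h_i\|\to0$ and $\int_0^T|1/D^{(p)}-\lambda_i^{(p)}|\,dt\to0$. Also, $1/D^{(p)}$ is an average of $\lambda_i^{(p)}$, continued as a constant after $T$, and so inherits its bounds. The resulting sequence of models is admissible and has the required risk.\hfill$\Box$

\subsection{Proof of Proposition \ref{sing}}
Let $W$ now denote the first coordinate of the Brownian motion, and take $X^{(1)}=W$. In model $\mathbb B_n$ put $X^{(2)}=n^{-1/4}W$, so that $\bC_n^{(12)}=n^{-1/4}$. For $\varrho\in(0,1)$ let
\[dU_t=dW_t-\varrho\,n^{1/4}\tanh(n^{1/4}U_t)\,dt,\qquad U_0=0 .\]
In model $\mathbb A_{n,\varrho}$ put $X^{(2)}=n^{-1/4}(W-U)$. This process has no martingale part and its drift is bounded by $\varrho$, so $\bC_n^{(12)}=0$.

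The process $\tilde U_v=n^{1/4}U_{v/\sqrt n}$ solves $d\tilde U=d\tilde W-\varrho\tanh(\tilde U)\,dv$ for a Brownian motion $\tilde W$. The Lyapunov function $\cosh(\varrho x)$ shows that $\sup_v\E\tilde U_v^2\le C_\varrho$. Given $W$, the two models differ by a shift of the Gaussian noise. The Kullback--Leibler divergence of the data law under $\mathbb A_{n,\varrho}$ from that under $\mathbb B_n$ is therefore at most $\frac12\sum_{i\le n}n^{-1/2}\E U_{i/n}^2\le C_\varrho$. Hence $\mathbb A_{n,\varrho}$ is contiguous to $\mathbb B_n$.

Estimators as in the statement would satisfy $n^{1/4}\tilde\vartheta_n\to1$ in probability under $\mathbb B_n$, and so under $\mathbb A_{n,\varrho}$ for each $\varrho$. The same then holds under $\mathbb A_{n,\varrho_n}$ for some $\varrho_n\to0$. Along this sequence the coefficients converge uniformly and the target is zero, a contradiction.\hfill$\Box$

\end{document}
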